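# Truncation and continuity for enhancement, entanglement and long-range percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two theorems on $\mathbb Z^d$, $d\ge2$, with no assumption on the decay of long connections. First, for every symmetric family of connected enhancements, the critical probabilities of the truncated models converge to that of the full model. This answers a question of Duncan, Schweinhart and Sivakoff, including their motivating case of entanglement percolation. Second, for every symmetric summable kernel, long-range percolation has the same truncation property and has no infinite cluster at criticality.

## 1. Results

Throughout, $d\ge2$. We write $|x|$ for the sup norm, $\|x\|$ for the Euclidean norm, $\Lambda_r(x)=\{y\in\mathbb Z^d:|y-x|\le r\}$ and $\Lambda_r=\Lambda_r(0)$. Let $\Gamma$ be the group of signed permutation matrices of determinant one.

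A *rule* is a pair $(T,S)$, where $S\subset\mathbb Z^d$ is finite and $T$ is a set of edges with endpoints in $S$. It *lies in* $D$ if $S\subset D$, and its diameter is that of $S$. It is *active* in an edge set $\omega$ if $T\subset\omega$. An active rule joins all vertices of $S$ to one another. The resulting components are the *clusters*.

Let $\mathcal C$ be the cluster of $0$. Let $C_b(A)$ be the union of the clusters meeting $A$ when only the rules lying in $\Lambda_b$ are used, and put $C_b=C_b(\{0\})$.

### 1.1 Enhancement percolation

An *enhancement model* consists of nearest-neighbour bond percolation $\omega\sim\mathbb P_p$ and any set of rules invariant under translations and $\Gamma$. This includes the models of [DSS1] whenever each enhanced graph $S\supset T$ is a connected subgraph of the complete graph on $\mathbb Z^d$. To see this, take the rules $(T,V(S))$ together with the single edges $(\{e\},e)$.

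Let $p_c$ be the critical probability, and let $p_L$ be the critical probability when only rules of diameter at most $L$ are used. Let $p_*$ be the infimum of those $p$ at which, for some $L$, the rules of diameter at most $L$ lying in $\mathbb Z^2\times[-L,L]^{d-2}$ produce an infinite cluster with positive probability. We set $\inf\emptyset=1$. Clearly $p_c\le\lim_Lp_L\le p_*$.

Duncan, Schweinhart and Sivakoff [DSS1] asked when $\lim_Lp_L=p_c$. They proved it for $d=2$ when each $S$ is a connected nearest-neighbour graph. For $d\ge3$ they proved a partial result for "rotund" families.

**Theorem A.** *In every enhancement model, $p_c=\lim_Lp_L=p_*$.*

*Moreover, for $0<\varepsilon<\alpha<1/4$ there are $c=c(d,\alpha)>0$ and $n_0=n_0(d,\alpha,\varepsilon)$, independent of the rules, such that*
$$\mathbb P_p(|\mathcal C|\ge n)\le n^{-c\varepsilon}\quad\text{whenever } n\ge n_0,\ \ p\in[2\alpha,1-2\alpha],\ \ p+\varepsilon<p_*.\tag{1}$$

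A finite subgraph $G$ of $\mathbb Z^3$ is *entangled* if no sphere in $\mathbb R^3\setminus G$ separates it. The rules $(G,V(G))$, with $G$ entangled, define the entanglement percolation of [DSS1]. Its threshold is the free entanglement threshold $p_e^0$ of Grimmett and Holroyd [GH].

**Corollary B.** *For $p>p_e^0$, entangled graphs of bounded size already percolate in a slab. In plaquette percolation on $\mathbb Z^3$ with density in $(0,1-p_e^0)$, the probability that a rectangular loop $\gamma$ in a lattice plane is contractible is $\exp(-(a+o(1))\mathrm{Area}(\gamma))$ as its sides grow, for some $a\in(0,\infty)$.*

The first statement is Theorem A. The area law is proved in [DSS2, Theorem 2] for densities below $1-p_c^{\lim}$, where $p_c^{\lim}$ is the limit of the thresholds for entangled graphs with at most $m$ edges. The first statement gives $p_c^{\lim}=p_e^0$.

Neither the connectedness hypothesis nor the form of (1) can be improved in general. Part (ii) below also shows that the identity between the percolation and susceptibility thresholds, the subject of the second question in [DSS1], can fail.

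**Proposition C.** *Let $d\ge2$.*

*(i) There is a symmetric family of enhancements with disconnected graphs $S\supset T$ for which $p_c<\lim_Lp_L$.*

*(ii) There is a symmetric family in which every $S$ is a box, $0<p_c<1$, and for $0<p<p_c$,*
$$\mathbb P_p(|\mathcal C|\ge n)\ge n^{-\log(p_c/p)/\log(1/p_c)-o(1)}$$
*along a sequence $n\to\infty$. In particular $\mathbb E_p|\mathcal C|=\infty$ for $p>p_c^2$.*

### 1.2 Long-range percolation

Let $J:\mathbb Z^d\setminus\{0\}\to[0,\infty)$ be nonzero, summable, even and $\Gamma$-invariant. Under $\mathbb P_\beta$, each pair $\{x,y\}$ is open independently with probability $1-e^{-\beta J(x-y)}$. The rules are the single edges. Put $\theta(\beta)=\mathbb P_\beta(|\mathcal C|=\infty)$, and define $\beta_c,\beta_L,\beta_*$ as above.

**Theorem D.** *For every such kernel, $\theta(\beta_c)=0$ and $\beta_c=\lim_L\beta_L=\beta_*$.*

Both conclusions were known only under tail conditions.

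- **Truncation** was proved by Meester and Steif [MS] for exponential decay, by Berger [Be] for power laws $|x|^{-s}$ with $d<s<2d$, and by Bäumler [Ba1] for $J(x)=O(|x|^{-2d})$. The non-summable problem is settled in [Ba2, HST].
- **The identity $\theta(\beta_c)=0$** was proved by Berger [Be] when $J(x)\ge c|x|^{-s}$ for some $s<2d$, and in [ARPS] for exponential decay in $d=2$. Most recently, Pei [P] proved it when $\liminf_n n^d\sum_{|x|>n}J(x)=0$.

The second group of results leaves open irregular kernels and the borderline power law $J(x)\asymp|x|^{-2d}$. For that power law the transition in $d=1$ is discontinuous [AN].

We do not treat kernels without rotation symmetry. We also do not treat wired entanglement, so the full sharpness question of [DSS2] remains open.

### 1.3 Tools and new ideas

Besides Harris's inequality and Russo's formula, we use three results. Write $I_e(G)$ for the probability that $e$ is pivotal for $G$. In the first two, $G$ is an increasing event of finitely many bits with parameter $t\in[\alpha,1-\alpha]$.

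- **Talagrand [T].** $\frac d{dt}\mathbb P_t(G)\ge c(\alpha)\,\mathbb P_t(G)(1-\mathbb P_t(G))\log(1/\max_eI_e(G))$.
- **Friedgut [F].** If $\sum_eI_e(G)\le I$ and $\lambda>0$, some event $G_0$ depending on at most $M(\alpha,I,\lambda)$ bits satisfies $\mathbb P_t(G\triangle G_0)\le\lambda$.
- **The Kozma–Nitzan inequality.** For independent bond percolation on a finite graph with arbitrary edge probabilities,
$$\mathbb P(o\leftrightarrow A,\ o\not\leftrightarrow g)\le\max_{a\in A}\mathbb P(a\not\leftrightarrow g).\tag{KN}$$
This was conjectured in [KN] and proved in 2026; see [G, Theorem 1] and the references there, and [O]. We use it only for Theorem D.

Both theorems reduce to the criterion of Section 2, which is in the tradition of [GM, KN, O].

For Theorem D, the new point is Lemma 2. If a cluster escapes from boxes only by very long jumps, its volume blows up within finitely many scales.

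For Theorem A, the obstacle is that enhancement models have no spatial Markov property. Theorem 4 replaces it with a general decoupling inequality, and Lemma 7 uses this to find a scale at which to renormalise.

## 2. A renormalisation criterion

This section covers both models, with $t$ standing for $p$ or $\beta$. Put
$$\rho=16d^2,\qquad K=20d\rho,\qquad N=2dK.$$

Given $r\ge1$, an *environment* consists of a finite vertex set $O$, a deterministic edge set $\zeta$, and a finite set of rules of the model that includes all those lying in $\Lambda_{Kr}$. For a set $\sigma$ of edges in $\Lambda_{Kr}$, let $U(\sigma)$ be the union of the clusters meeting $O$, for these rules, in $\sigma\cup\zeta$.

A *relay at $(t,\varepsilon)$*, where $\varepsilon\ge0$, consists of integers $r\ge1$ and $1\le m\le|\Lambda_r|$ and a vector $v\in\mathbb Z^d$ with $\rho r\le\|v\|\le Kr$, such that in every environment
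$$\mathbb P\big(|U(\omega)\cap\Lambda_r|\ge m,\ \ |U(\omega\cup\xi)\cap\Lambda_{3r}(v)|<7^dm\big)\le\delta_*.\tag{2}$$
Here $\omega\sim\mathbb P_t$ and $\xi\sim\mathbb P_\varepsilon$ are independent configurations on the edges in $\Lambda_{Kr}$. The constant $\delta_*=\delta_*(d)>0$ is fixed in the next proof.

**Proposition 1.** *If there is a relay at $(t,\varepsilon)$, then $t_*\le t+81N\varepsilon$.*

*Proof.* **Steering.** Put $R=Nr$. We claim that for all $x,y$ there is $\gamma\in\Gamma$ such that
$$\|y'-x\|\le\max(2R,\ \|y-x\|-r)\quad\text{for all }y'\in\Lambda_{3r}(y+\gamma v).\tag{3}$$
Let $D=\|y-x\|$. If $D<R$, any $\gamma$ works.

Otherwise take $\gamma$ uniform and set $Y=\langle\gamma v,x-y\rangle/(\|v\|D)$. Since $\Gamma$ acts irreducibly on $\mathbb R^d$, we have $\mathbb EY=0$ and $\mathbb EY^2=1/d$. As $|Y|\le1$, some $\gamma$ has $Y\ge1/(2d)$. Since $D\ge2d\|v\|$, for this $\gamma$,
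$$\|y+\gamma v-x\|^2\le D^2-D\|v\|/(2d)\le(D-\|v\|/(4d))^2.$$
Now (3) follows from $\|v\|/(4d)\ge4dr$.

**Blocks.** For $z\in\{0,1,\dots\}^2$, put $x_z=(Rz_1,Rz_2,0,\dots,0)$ and $D_z=\Lambda_{4R}(x_z)$. Take $\omega\sim\mathbb P_t$ and independent layers $\xi_{z,1},\dots,\xi_{z,N}\sim\mathbb P_\varepsilon$ on the edges in $D_z$. Each edge lies in at most $81$ blocks, so the union of all these configurations is dominated by $\mathbb P_{t+81N\varepsilon}$.

Order the sites coordinatewise. Let $U_{z,i}$ be the union of the clusters meeting $\Lambda_r$, using the rules lying in some $D_w$ with $w\le z$. The configuration used consists of $\omega$, all layers of the sites $w<z$, and $\xi_{z,1},\dots,\xi_{z,i}$. Define
$$G_{z,i}=\big\{\exists\,y\in r\mathbb Z^d:\ \|y-x_z\|\le3R-ir,\ \ |U_{z,i}\cap\Lambda_r(y)|\ge m\big\}.$$
Then $G_{0,0}$ always holds, and $G_{z,N}\subset G_{z+e_j,0}$ for $j=1,2$. Call $z$ *bad* if $G_{z,0}$ holds and $G_{z,N}$ fails.

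Let $\mathcal F_z$ be generated by the layers of the sites $w\ne z$ and by $\omega$ on the edges not in $D_z$. Fix $i<N$ and a candidate $y$, and choose $\gamma$ by (3) with $x=x_z$. We have $\Lambda_{Kr}(y)\subset D_z$. Condition on $\mathcal F_z$, on $\xi_{z,1},\dots,\xi_{z,i}$, and on $\omega$ outside the edges in $\Lambda_{Kr}(y)$. This produces an environment, so (2) applies after a translation and a rotation.

The box $\Lambda_{3r}(y+\gamma v)$ is covered by at most $7^d$ boxes $\Lambda_r(y')$ centred at its points $y'\in r\mathbb Z^d$. A union bound over $i$ and $y$ therefore gives
$$\mathbb P(z\text{ bad}\mid\mathcal F_z)\le\delta_1:=N(6N+1)^d\delta_*.$$

Suppose $w_1+w_2\le z_1+z_2$ and $|w-z|\ge9$. Then every $u\le w$ has $|u-z|\ge9$, so $D_u\cap D_z=\emptyset$. Hence $\{w\text{ bad}\}\in\mathcal F_z$. Keeping one residue class modulo $9$ and conditioning successively, any $k$ given sites are all bad with probability at most $\delta_1^{k/81}$.

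**Contours.** Let $W$ be the set of sites reached from $0$ by up-right paths with no bad site. If $W$ is finite and nonempty, its outer boundary is a dual circuit around $0$, of some length $\ell$. Half of its edges have $W$ on their left or below them, and the site across each such edge is bad. So the circuit determines at least $\ell/4$ bad sites, and
$$\mathbb P(|W|<\infty)\le\delta_1+\sum_{\ell\ge4}\ell\,3^\ell\delta_1^{\ell/324}.$$
Fix $\delta_*$ so that this is less than $1$. Since $G_{z,N}$ holds for all $z\in W$, with positive probability $\Lambda_r$ meets an infinite cluster of rules each lying in a single block. ∎

We record the geometry used in both applications. Let $L\ge2\rho$ and $r=\lfloor L/(2\rho)\rfloor$. Then $\Lambda_{6L}\subset\Lambda_{Kr}$, and $L/2\le|v|\le5L$ implies $\rho r\le\|v\|\le Kr$. Every subset of $\Lambda_{5L}$ is covered by at most $N_1=N_1(d)$ boxes $\Lambda_r(u)$ centred in that subset.

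## 3. Long-range percolation

Assume $\theta(\beta)>0$ and fix $u$ with $J(u)>0$. A *segment* is a set $\Sigma=\{0,u,\dots,\ell u\}$, regarded also as a path.

### 3.1 Many exits at a single scale

**Lemma 2.** *For every $\delta\in(0,1)$ there is a segment $\Sigma$ such that, for every $M$, there are arbitrarily large $L$ with*
$$\mathbb P_\beta\big(|C_{5L}(\Sigma)\setminus\Lambda_L|\ge M\big)>1-\delta.$$

*Proof.* By ergodicity under translation by $u$, choose $\Sigma$ with $\mathbb P(\Sigma\not\leftrightarrow\infty)<\delta^2/8$. Suppose the conclusion fails for some $M$ and all $L=2^k$ with $k\ge k_0$, where $\Sigma\subset\Lambda_{2^{k_0}}$.

Write $J(A,B)=\sum_{x\in A,y\in B}J(x-y)$, and put
$$W_k=C_{2^k}(\Sigma),\qquad X_k=J(W_k,\Lambda_{5\cdot2^k}\setminus\Lambda_{2^k}),\qquad Y_k=J(W_k,\Lambda_{5\cdot2^k}^{\,c}),$$
$$t_j=\sum_{2^j<|x|\le2^{j+1}}J(x).$$

**No single scale carries much weight.** Given $W_k$, the vertices $y\notin\Lambda_{2^k}$ are joined to $W_k$ by an open edge independently. The probability for $y$ is at least $cJ(W_k,y)$, because $J(W_k,y)\le\sum_xJ(x)$.

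So there is $K_0$ such that, if $X_k\ge K_0$, at least $M$ vertices of $\Lambda_{5\cdot2^k}\setminus\Lambda_{2^k}$ are joined to $W_k$ with conditional probability at least $1-\delta/2$. Our supposition then gives
$$\mathbb P(X_k\ge K_0)\le1-\delta/2\qquad(k\ge k_0).\tag{4}$$

Call $(k,n)$ *admissible* if $k\ge k_0$, $n>0$ is real, and $\mathbb P(|W_k|\ge n)>1-\delta/2$. For $j>k$ we have $X_{j-1}\ge|W_k|t_j$. Thus (4) implies
$$nt_j<K_0\qquad\text{for admissible }(k,n)\text{ and all }j>k.\tag{5}$$

**The total far weight is large.** Given the edges in $\Lambda_{2^k}$, the probability of $\{\Sigma\not\leftrightarrow\infty\}$ is at least $e^{-\beta(X_k+Y_k)}$. By Lévy's zero–one law, $X_k+Y_k\to\infty$ almost surely on $\{\Sigma\leftrightarrow\infty\}$.

Let $Q_0$ be a large constant. For large $k$, Harris's inequality gives
$$\mathbb P(X_k<K_0)\,\mathbb P(Y_k<2Q_0)\le\mathbb P(X_k+Y_k<K_0+2Q_0)<\delta^2/8.$$
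By (4), $\mathbb P(Y_k<2Q_0)<\delta/4$. Since $Y_k\le|W_k|\sum_{j\ge k+2}t_j$, we obtain $k$, $n$ and a finite $k^*$ with
$$\mathbb P(|W_k|\ge n)>1-\delta/4,\qquad Q(k,n):=n\sum_{j=k+2}^{k^*}t_j\ge Q_0.\tag{6}$$
Keep $k^*$ fixed from now on.

**Blow-up.** Let $(k,n)$ be any admissible pair with $Q=Q(k,n)\ge Q_0$. Let $k'$ be least with $n\sum_{j=k+2}^{k'}t_j\ge Q/4$. If $Q_0\ge16K_0$, then (5) gives
$$Q(k'+2,4n)\ge4(3Q/4-4K_0)\ge2Q.\tag{7}$$

Let $\mathcal J$ be a parity class of $[k+2,k']$ with $n\sum_{j\in\mathcal J}t_j\ge Q/8$. Condition on $W_k$, with $|W_k|\ge n$. Independently for each $j\in\mathcal J$, some open edge of length in $(2^j,2^{j+1}]$ leaves $W_k$ with probability at least $1-e^{-\beta nt_j}$. By (5), this is at least $c\,nt_j$. When there is such an edge, let $y_j$ be the far end of one.

The boxes $\Lambda_{2^k}(y_j)$ lie in $\Lambda_{2^{k'+2}}$ and are disjoint from each other and from $\Lambda_{2^k}$. Their edges have not been examined. By Harris's inequality, the cluster of $y_j$ in its box has at least $n$ vertices with probability at least $\frac12\mathbb P(\text{the path }\Sigma\text{ is open})$.

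The number of $j$ for which both steps succeed is thus a sum of independent indicators with mean at least $c'Q$. Chebyshev's inequality gives
$$\mathbb P(|W_{k'+2}|\ge4n)\ge\mathbb P(|W_k|\ge n)-C/Q,\tag{8}$$
where $C$ depends only on $\beta,K_0,\Sigma$.

Take $Q_0\ge\max(16K_0,8C/\delta)$ and iterate $(k,n)\mapsto(k'+2,4n)$, starting from (6). By (7), the losses in (8) sum to at most $\delta/4$, so every pair is admissible and has $Q\ge Q_0$. But $k$ increases at each step, and $Q(k,n)=0$ once $k>k^*$. This is a contradiction. ∎

### 3.2 Gluing

The second half of the next proof follows the seed argument of [KN, O, P]. Random marking replaces the boundary layers used there, which long edges can jump over.

**Lemma 3.** *For $\delta,c_1\in(0,1)$ there are $\delta'=\delta'(\delta)>0$ and $m'=m'(\delta,c_1)$ with the following property. Consider independent percolation on a finite multigraph with vertices $o,g$ and a family of vertex-disjoint paths, called tiles. Suppose that each tile $\tau$ is fully open with the same probability $\pi\ge c_1$, is fully closed with probability at least $c_1$, and satisfies $\mathbb P(\tau\not\leftrightarrow g)\le\delta'$. If $Z$ is the number of tiles met by the cluster of $o$, then*
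$$\mathbb P(Z\ge m',\ o\not\leftrightarrow g)\le\delta.$$

*Proof.* Put $s=\log(4/\delta)$, $\delta'=\delta^2/(16(s+1))$ and $k=\lceil s/\pi\rceil$. Mark the tiles independently with probability $h$. Let $C^-$ be the cluster of $o$ after the edges of all marked tiles are deleted. Let $X$ and $X^-$ be the numbers of marked tiles met by the cluster of $o$ and by $C^-$, respectively.

Given the marks and $C^-$, the edges of the marked tiles retain their product law. If the marked tiles met by $C^-$ are fully closed, then $X=X^-$. Hence
$$\mathbb P(1\le X^-<k)\le c_1^{-k}\,\mathbb P(1\le X<k).$$

Given $Z$, the variable $X$ is binomial, and $\int_0^1\binom Zjh^{j-1}(1-h)^{Z-j}\,dh=1/j$ for $1\le j\le Z$. So some $h\in[m'^{-1/2},1]$ has $\mathbb P(1\le X<k)\le2k/\log m'$. Fix this $h$. Since $X^-=0$ implies $X=0$, for large $m'$ we get
$$\mathbb P(Z\ge m',\ X^-<k)\le e^{-\sqrt{m'}}+2kc_1^{-k}/\log m'\le\delta/4.$$

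Let $\mathcal G$ record the marks and the edges of the marked tiles. Put
$$A=\{a:\mathbb P(a\not\leftrightarrow g\mid\mathcal G)\le\delta/4\}.$$
Applying (KN) conditionally on $\mathcal G$ gives $\mathbb P(o\leftrightarrow A,\ o\not\leftrightarrow g)\le\delta/4$.

Finally, condition on the marks and on $C^-$, with $X^-\ge k$. Select $k$ marked tiles met by $C^-$. The probability that none is fully open is at most $e^{-s}=\delta/4$. For each selected $\tau$, the inequalities of Markov and Harris bound the probability that it is fully open but not contained in $A$ by
$$(4/\delta)\,\mathbb P(\tau\text{ fully open},\ \tau\not\leftrightarrow g)\le4\pi\delta'/\delta.$$
These $k$ bounds sum to at most $\delta/4$. Hence $\mathbb P(X^-\ge k,\ o\not\leftrightarrow A)\le\delta/2$. Adding the three estimates proves the lemma. ∎

### 3.3 Proof of Theorem D

Choose constants in the following order.

1. Put $\delta=\delta_*/2$ and take $\delta'$ from Lemma 3.
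2. Take $\Sigma$ from Lemma 2 with error $(\delta'/2)^{N_1}$.
3. Take $c_1$ valid for the path $\Sigma$ at all parameters in $[\beta/2,\beta]$, and take $m'$ from Lemma 3.
4. Put $m=|\Sigma|m'$ and $h=\delta/(7^dm)$. Choose $M$ with $(1-h)^M\le\delta'/2$.
5. Apply Lemma 2 with $N_1M$. Take $L$ so large that $r=\lfloor L/(2\rho)\rfloor$ satisfies $\Sigma\subset\Lambda_r$ and $m\le|\Lambda_r|$.

Cover $\Lambda_{5L}\setminus\Lambda_L$ by $N_1$ boxes of radius $r$. By Harris's inequality, one centre $v\in\Lambda_{5L}\setminus\Lambda_L$ satisfies
$$\mathbb P_\beta\big(|C_{5L}(\Sigma)\cap\Lambda_r(v)|\ge M\big)>1-\delta'/2.\tag{9}$$
This event involves finitely many edges, so (9) also holds at some $\beta'\in(\beta/2,\beta)$.

We claim that $(r,m,v)$ is a relay at $(\beta',0)$. Represent a given environment as a finite multigraph, with the usable edges of $\zeta$ as additional edges of probability one. Join a new vertex $o$ to each vertex of $O$ with probability one. Join a new vertex $g$ to each vertex of $\Lambda_{3r}(v)$ with probability $h$.

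Partition $\mathbb Z^d$ into translates of $\Sigma$, and take as tiles those that meet $\Lambda_r$. Such a tile $x+\Sigma$ has $x\in\Lambda_{2r}$. By (9) and the choice of $M$, it is connected to $g$ with probability at least $1-\delta'$. Lemma 3 gives
$$\mathbb P(|U\cap\Lambda_r|\ge m,\ o\not\leftrightarrow g)\le\delta.$$
Also $\mathbb P(|U\cap\Lambda_{3r}(v)|<7^dm,\ o\leftrightarrow g)\le7^dmh=\delta$. Together these give (2).

By Proposition 1, $\beta_*\le\beta'<\beta$. This holds whenever $\theta(\beta)>0$. Since $\beta_c\le\beta_*$, we conclude that $\beta_*=\beta_c$ and $\theta(\beta_c)=0$. ∎

## 4. A decoupling inequality

Let $E$ be a finite set of bits, $X$ a set, and $a:E\to X$ a map. We call $a(e)$ the *anchor* of $e$. An increasing map $U:2^E\to2^X$ is *self-witnessing* if
$$a(e)\notin U(\omega)\quad\Longrightarrow\quad U(\omega\setminus\{e\})=U(\omega).$$

In our applications, $a(e)$ is an endpoint of the edge $e$. Fix finitely many rules, an edge set $\zeta$, and an upward closed family $\mathcal P$ of vertex sets. Then the union of those clusters of $\omega\cup\zeta$ that belong to $\mathcal P$ is self-witnessing. Indeed, closing $e$ can only break up the cluster of $a(e)$.

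**Theorem 4.** *Let $U,V$ be self-witnessing and $0<\varepsilon\le p\le1-\varepsilon$. Put $\kappa(\varepsilon)=\exp(-4\varepsilon^{-9})$. Then*
$$\mathbb P_{p+\varepsilon}\big(U(\omega)\cap V(\omega)\ne\emptyset\big)\ \ge\ \kappa(\varepsilon)\,(\mathbb P_p\otimes\mathbb P_p)\big(U(\omega)\cap V(\omega')\ne\emptyset\big).$$

*Proof.* Let $F=\{U(\omega)\cap V(\omega')\ne\emptyset\}$.

**A chain of pivotal sets.** Fix $\omega'$. For $A\subset X$, put
$$\Pi(A)=\{e\in\omega':A\cap V(\omega'\setminus\{e\})=\emptyset\}.$$
This set decreases as $A$ grows. We claim that
$$e\in\Pi(A),\ \ a(e)\in B\quad\Longrightarrow\quad\Pi(B)\subset\Pi(A).\tag{10}$$
Indeed, if $f\in\Pi(B)$, then $a(e)\notin V(\omega'\setminus\{f\})$. Hence
$$V(\omega'\setminus\{f\})=V(\omega'\setminus\{e,f\})\subset V(\omega'\setminus\{e\}),$$
and the last set misses $A$.

For $P\subset\omega'$, let $E_P\subset F$ be the event that both of the following hold:

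- (a) some $\sigma\subset\omega$ has $U(\sigma)\cap V(\omega')\ne\emptyset$ and $\Pi(U(\sigma))=P$;
- (b) $P\subset\Pi(U(\omega\setminus P))$.

On $F$, the event $E_P$ holds for $P=\Pi(U(\omega))$. For fixed $\omega\setminus P$, the event $E_P$ is increasing in $\omega\cap P$.

The sets $P$ for which $E_P$ holds form a chain. To see this, suppose $E_P$ and $E_Q$ hold, and take $\sigma$ from (a) for $P$. If $U(\sigma)$ contains the anchor of a bit of $Q$, then $P\subset Q$ by (10). Otherwise $U(\sigma)=U(\sigma\setminus Q)\subset U(\omega\setminus Q)$, and (b) for $Q$ gives $Q\subset P$. Therefore
$$\sum_{P:\,|P|=k}\mathbf 1_{E_P}\le\mathbf 1_F\qquad\text{for every }k.\tag{11}$$

**Interpolation.** For $s\in[p,1-\varepsilon]$, sample $\omega\sim\mathbb P_p$. Given $\omega$, put each bit in $\omega'$ independently, with probability
$$r_1=s\,e^{\varepsilon(s-p)}\ \text{ if it lies in }\omega,\qquad r_0=\frac{p(1-s)}{1-p}\,e^{\varepsilon(s-p)}\ \text{ otherwise}.$$
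Here $r_0\le r_1\le(1-\varepsilon)e^\varepsilon\le1$. Let $\Phi(s)$ be the probability of $F$.

At $s=p$, the two configurations are independent with law $\mathbb P_p$. At $s=1-\varepsilon$, their union is a product configuration of density at most $p+\varepsilon$. So it suffices to show that $\Phi'\ge-4\varepsilon^{-9}\Phi$.

Write $\Pi=\Pi(U(\omega))$. On $F$, this is the set of open pivotal bits of $\omega'$. Russo's formula, applied conditionally on $\omega$, gives
$$\Phi'(s)=\mathbb E\Big[\mathbf 1_F\Big(\frac{|\Pi\cap\omega|-s|\Pi|}{s(1-s)}+\varepsilon|\Pi|\Big)\Big].$$
Call $P$ *thin* if $|P\cap\omega|<(s-\varepsilon s(1-s))|P|$. The integrand is nonnegative unless $\Pi$ is thin, and it is always at least $-|\Pi|/\varepsilon$.

Given $\omega'$, the bits of $\omega$ are independent, and those in $\omega'$ have parameter $s$. Since $s(1-s)\ge\varepsilon/2$, Hoeffding's inequality shows that a fixed $P\subset\omega'$ of size $k$ is thin with probability at most $e^{-\varepsilon^4k/2}$.

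Thinness is decreasing in $\omega\cap P$. Applying Harris's inequality on $P$, and then (11), we get
$$\mathbb P(F,\ |\Pi|=k,\ \Pi\text{ thin}\mid\omega')\le\sum_{|P|=k}\mathbb P(E_P,\ P\text{ thin}\mid\omega')\le e^{-\varepsilon^4k/2}\,\mathbb P(F\mid\omega').$$
Hence $\Phi'\ge-\varepsilon^{-1}\Phi\sum_kke^{-\varepsilon^4k/2}\ge-4\varepsilon^{-9}\Phi$. ∎

Friedgut's theorem turns this into a statement with small error. Let $(\omega_t)$ be the standard monotone coupling.

**Corollary 5.** *For $\alpha,\varepsilon,\delta>0$ there is $\delta'>0$ with the following property. Let $U,V$ be self-witnessing and $\alpha\le p\le1-\alpha-\varepsilon$. Let $\mathcal A$ be a family of subsets of $X$ with $\mathbb P_p(A\cap V=\emptyset)\le\delta'$ for every $A\in\mathcal A$. Then*
$$\mathbb P\big(U(\omega_p)\text{ contains a member of }\mathcal A,\ \ U(\omega_{p+\varepsilon})\cap V(\omega_{p+\varepsilon})=\emptyset\big)\le\delta.$$

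*Proof.* We may assume $\varepsilon\le\alpha$. Let $H$ be the event that $U$ contains a member of $\mathcal A$, and let $G=\{U\cap V\ne\emptyset\}$. Put $\kappa=\kappa(\varepsilon/2)$ and $\lambda=\kappa\delta/3$.

At some $t\in[p+\varepsilon/2,p+\varepsilon]$ we have $\sum_eI_e(G)\le2/\varepsilon$. So $\mathbb P_t(G\triangle G_0)\le\lambda$ for an event $G_0$ depending on a set $B$ of at most $M=M(\alpha,2/\varepsilon,\lambda)$ bits. Take $\delta'=\alpha^M/2$.

For $\zeta\subset B$, put
$$g(\zeta)=\mathbb P_t(G\mid\omega\cap B=\zeta),\qquad h(\zeta)=\mathbb P_p(H\mid\omega\cap B=\zeta).$$
Each $\zeta$ has probability at least $\alpha^M$. So, given $\zeta$, each $A\in\mathcal A$ meets $V$ with probability at least $1/2$ at parameter $p$. Fixing bits preserves the self-witnessing property, so Theorem 4 gives $g\ge\kappa h/2$.

Since $h$ is increasing,
$$\mathbb P(\omega_p\in H,\ \omega_t\notin G_0)\le\mathbb E\big[h(\omega_t\cap B)\mathbf 1_{\omega_t\notin G_0}\big]\le\frac2\kappa\,\mathbb P_t(G\setminus G_0)\le\frac{2\delta}3.$$
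Adding $\mathbb P_t(G_0\setminus G)\le\delta/3$ finishes the proof. ∎

## 5. Proof of Theorem A

In this section, all percolation densities other than sprinkling increments lie in $[\alpha,1-\alpha]$. Constants depend only on $d$ and $\alpha$, and $\eta>0$ is smaller than a suitable such constant.

### 5.1 Every large set sees every moderately rare event

The encoding of a ghost field by bits in the next proof is borrowed from [EH].

**Lemma 6.** *There are $C_1,m_0$ with the following property. Let $m\ge m_0$ and $m^{-\eta}\le1/2$. Let $\mathcal E$ be an increasing event of finitely many edges with $\mathbb P_p(\mathcal E)\ge m^{-\eta}$, and let $\mathcal E_x$ be its translate by $x$. Then every set $A$ of $m$ vertices satisfies*
$$\mathbb P_{p+C_1\eta}\Big(\bigcup_{x\in A}\mathcal E_x\Big)\ge1-m^{-\eta}.$$

*Proof.* Put $p_1=p+C_1\eta$, and let $k$ be least with $p_1^k\le m^{-3/4}$. For small $\eta$ and large $m$, we have $p^k\ge(\alpha m^{-3/4})^{6/5}\ge1/m$.

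Attach $k$ extra bits to each $x\in A$, and call $x$ *green* if they are all open. Let $G$ be the event that $\mathcal E_x$ holds for some green $x$. With $Z=\sum_{x\in A}\mathbf 1_{\mathcal E_x}$,
$$\mathbb P_p(G)\ge\mathbb E_p[1-(1-1/m)^Z]\ge\mathbb E_p[Z]/(2m)\ge m^{-\eta}/2.$$

Let $t\in[p,p_1]$. An extra bit has influence at most $m^{-3/4}/\alpha$. Bessel's inequality gives $t(1-t)\sum_fI_f(\mathcal E)^2\le1$. So by Cauchy–Schwarz, every edge $e$ satisfies
$$I_e(G)\le t^k\sum_{x\in A}I_{e-x}(\mathcal E)\le Cm^{-1/4}.$$

By Talagrand's inequality, the log-odds of $G$ grow at rate at least $c\log m$ on $[p,p_1]$, with $c$ independent of $C_1$. An increase of $3\eta\log m$ suffices, so we take $C_1=3/c$. ∎

### 5.2 Either one scale is significant, or the volume grows

Consider the two statements
$$\mathsf H(p,n,\eta):\qquad\log n\ge\eta^{-21}\ \text{ and }\ \mathbb P_p(|\mathcal C|\ge n)\ge n^{-\eta};$$
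$$\mathsf S(p,n,\eta):\qquad\mathbb P_p\big(|C_{2L}|\ge n,\ C_{2L}\not\subset\Lambda_{L-1}\big)\ge n^{-14\eta}\ \text{ for some integer }L\ge1.$$

On $\{|\mathcal C|\ge n\}$, with $n\ge2$, let $B$ be least with $|C_B|\ge n$, and put $\mathsf j=\lfloor\log_2B\rfloor$. The set $C_B$ contains a point of norm $B$, since otherwise $C_B=C_{B-1}$. Hence
$$\mathbb P_p(\mathsf j=j)\ge n^{-14\eta}\text{ for some }j\quad\Longrightarrow\quad\mathsf S(p,n,\eta).\tag{12}$$

**Lemma 7.** *There is $C_2$ such that, if $\mathsf H(p,n,\eta)$ holds and $\mathsf S(p,n,\eta)$ fails, then $\mathsf H(p+C_2\eta,\ n^{2^{21}},\ \eta/2)$ holds.*

*Proof.* Put
$$q=n^{-\eta},\qquad\kappa=\kappa(\eta^2),\qquad\lambda=4^{-d-1}\kappa,\qquad k=\lceil1/\eta\rceil.$$
We have $q\le\exp(-\eta^{-20})$ and $\kappa=\exp(-4\eta^{-18})$. So for small $\eta$,
$$\lambda^k\ge6q,\qquad2^k\le1/q,\qquad\eta2^k\ge2^{21}.$$

**Step 1: many separated shells.** The distribution of $\mathsf j$ has total mass at least $q$. By (12), its atoms are smaller than $q^{14}$. Let $j_0'$ be least with $\mathbb P_p(\mathsf j\le j_0')\ge q/3$. Mass at least $q/2$ remains above $j_0'$.

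Starting there, alternately skip seven integers and take a shortest interval $[j_i,j_i']$ of mass at least $q^{14}$. Each round uses mass at most $9q^{14}$, so we obtain at least $q^{-12}$ intervals. Put $b_i=2^{j_i'+2}$ and $a_i=2^{j_i-1}=32b_{i-1}$. Then
$$\mathbb P_p(|C_{b_0}|\ge n)\ge q/3,\qquad\mathbb P_p(C_{b_i/2}\text{ has a point of norm}\ge2a_i)\ge q^{14}.$$

Let $V$ be the union of the clusters in $\Lambda_{b_i}$ that have a point of norm at least $a_i$. By Lemma 6, at parameter $p+14C_1\eta$, every $n$-point subset of $\Lambda_{b_0}$ meets $V$ with probability at least $1/2$. Apply Theorem 4 with $U=C_{b_i}$. At $p'=p+14C_1\eta+\eta^2$, it gives
$$\mathbb P_{p'}(C_{b_i}\text{ has a point of norm}\ge a_i)\ge\kappa q/6\ge q^2.\tag{13}$$

For an interval $I$ of shell indices, put $a_I=a_{\min I}$ and $b_I=\sum_{i\in I}b_i$. Let $\mathsf A(I,\nu)$ be the event that $C_{b_I}$ contains at least $\nu$ points at mutual distances at least $a_I$.

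Form $2^k$ consecutive intervals, each with $M=\lceil2q^{-10}\rceil$ indices. This is possible because $2^kM\le q^{-12}$. Within one interval $I$, the number of events in (13) that occur is at most $M$ and has mean at least $q^2M$. Points of different shells $\{a_i\le|x|\le b_i\}$, $i\in I$, are at distance at least $a_I$. Thus
$$\mathbb P_{p'}(\mathsf A(I,q^{-8}))\ge q^2/2.\tag{14}$$

**Step 2: adjacent intervals multiply.** Let $I<I'$ be adjacent intervals. Suppose that $\mathsf A(I,\nu)$ and $\mathsf A(I',\nu)$ both have $\mathbb P_t$-probability at least $u$, where $u\nu\ge1$. We claim that
$$\mathbb P_{t+\eta^2}\big(\mathsf A(I\cup I',\lambda u^2\nu^2)\big)\ge\lambda u.\tag{15}$$

Write $a=a_I$, $b=b_I$ and $b'=b_{I'}$. Note that $a\le b$ and $a_{I'}\ge16b$. Partition $\mathbb Z^d$ into cubic cells of side $b$. Call a set *rich* at a cell $Q$ if it has at least $\nu$ points in $Q+\Lambda_b$ at mutual distances at least $a$.

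Mark the cells independently with probability $h=1/(u\nu)$. Let $U=C_{b+b'}$, and let $V$ be the union of the clusters in $\Lambda_{b+b'}$ that are rich at some marked cell.

Take $\omega,\omega'$ independent with law $\mathbb P_t$. With probability at least $u$, the set $U(\omega)$ contains at least $\nu$ points of $\Lambda_{b'}$ at mutual distances at least $16b$. For each such point $x$, independently and with probability at least $hu=1/\nu$, its cell is marked and the translate of $\mathsf A(I,\nu)$ by $x$ holds in $\omega'$. In that case $x\in V(\omega')$. So $U(\omega)$ meets $V(\omega')$ with probability at least $u/2$.

Apply Theorem 4 for fixed marks, and average over the marks. At parameter $t+\eta^2$, the set $U$ is rich at a marked cell with probability at least $\kappa u/2$.

Let $Y$ be the number of cells at which $U$ is rich. For every $y$, the last probability is at most $\mathbb P(Y\ge y)+hy$. Taking $y=\kappa u^2\nu/4$ gives $\mathbb P(Y\ge y)\ge\kappa u/4$.

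Among $Y$ cells, at least $4^{-d}Y$ are congruent modulo $4b$. Their enlargements $Q+\Lambda_b$ are at mutual distances at least $b$. So $U$ has at least $4^{-d}Y\nu$ points at mutual distances at least $a$. This proves (15).

**Step 3: iteration.** Starting from (14), merge the intervals in pairs $k$ times. Put
$$u_i=\lambda^iq^2/2,\qquad\nu_i=q^{-7-2^i}.$$
For $i\le k$ we have $u_i\ge q^3$, hence $u_i\nu_i\ge1$ and $\lambda u_i^2\nu_i^2\ge q^7\nu_i^2=\nu_{i+1}$. So (15) yields
$$\mathbb P_{p'+k\eta^2}(|\mathcal C|\ge\nu_k)\ge q^3.$$
Finally, $\nu_k\ge n^{\eta2^k}\ge n^{2^{21}}$, $q^3\ge(n^{2^{21}})^{-\eta/2}$, and $p'+k\eta^2\le p+C_2\eta$. ∎

### 5.3 One significant scale gives a relay

**Lemma 8.** *There is $C_3$ such that, if $\mathsf S(p,n,\eta)$ holds and $n\ge n_1(d,\alpha,\eta)$, then there is a relay at $(p+C_3\eta,\eta)$.*

*Proof.* Take $L$ from $\mathsf S$. It is large because $|\Lambda_{2L}|\ge n$. Put $r=\lfloor L/(2\rho)\rfloor$. By the pigeonhole principle, there are $u,w\in\Lambda_{2L}$ with $|w|\ge L$ such that each of the events
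$$\{|C_{2L}\cap\Lambda_r(u)|\ge n/N_1\},\qquad\{C_{2L}\cap\Lambda_r(w)\ne\emptyset\}$$
has $\mathbb P_p$-probability at least $n^{-14\eta}/N_1$.

Put $v=u$ if $|u|\ge L/2$, and $v=u+w$ otherwise. Then $L/2\le|v|\le4L$. We claim that
$$\mathbb P_{p+\eta}\big(|C_{4L}\cap\Lambda_{2r}(v)|\ge n/N_1\big)\ge\kappa(\eta)\,n^{-28\eta}/N_1^2\ge n^{-30\eta}.\tag{16}$$
The second inequality holds for large $n$. If $v=u$, the first is immediate.

Otherwise apply Theorem 4 with $U=C_{4L}$. For $V$, take the union of the clusters in $\Lambda_{4L}$ with at least $n/N_1$ points in $\Lambda_{2r}(v)$. If the second event holds in $\omega$, pick $x\in C_{2L}\cap\Lambda_r(w)$. If the translate by $x$ of the first event holds in $\omega'$, then $x\in U(\omega)\cap V(\omega')$. This proves (16).

Let $m=\lceil\sqrt n\rceil$, so that $7^dm\le n/N_1\le|\Lambda_r|$. In a given environment, now let $V$ be the union of the clusters with at least $7^dm$ points in $\Lambda_{3r}(v)$.

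Put $C_3=1+60C_1$. By (16) and Lemma 6, at parameter $p+C_3\eta$, each $m$-point subset of $\Lambda_r$ misses $V$ with probability at most $m^{-60\eta}$. This bound is uniform over environments and tends to $0$ as $n\to\infty$.

Adding $\xi\sim\mathbb P_\eta$ raises the density by at least $\alpha\eta$. Corollary 5, with $\varepsilon=\alpha\eta$ and $\delta=\delta_*$, now gives (2) for large $n$. ∎

### 5.4 Conclusion

Put $\eta=2c\varepsilon$. Choose $c=c(d,\alpha)$ so small that the lemmas apply and
$$(2C_2+C_3+81N)\eta\le\varepsilon.$$
Suppose $\mathbb P_p(|\mathcal C|\ge n)>n^{-c\varepsilon}$ for some $n\ge n_0:=\max(n_1,\exp(\eta^{-21}))$. We show that $p_*\le p+\varepsilon$, which proves (1).

By monotone convergence, $\mathsf H(p,n,\eta)$ holds after discarding all rules of diameter above some $L_0$. We work in this truncated model, whose value of $p_*$ is at least the original one.

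Apply Lemma 7 repeatedly for as long as $\mathsf S$ fails. This produces triples
$$(p^{(i)},n^{(i)},\eta^{(i)}),\qquad p^{(i)}\le p+2C_2\eta,\quad n^{(i)}=n^{2^{21i}},\quad\eta^{(i)}=2^{-i}\eta,$$
each satisfying $\mathsf H$.

The process stops. Indeed, at stage $i$ the cluster can be grown to size $n^{(i)}$ by at most $n^{(i)}$ rules, so $B\le n^{(i)}L_0$. Thus $\mathsf j$ takes at most $1+\log_2(n^{(i)}L_0)$ values, and their total mass is at least
$$q=(n^{(i)})^{-\eta^{(i)}},\qquad\text{where }q\le\exp\big(-(\log n^{(i)})^{20/21}\big).$$
For large $i$, some value therefore has mass at least $q^{14}$, and (12) gives $\mathsf S$.

At the stopping stage $\mathsf S(p^{(i)},n^{(i)},\eta)$ also holds, since $\eta^{(i)}\le\eta$. Lemma 8 and Proposition 1 give $p_*\le p+\varepsilon$.

Finally, (1) shows that there is no infinite cluster at any $p\in(0,p_*)$. Hence $p_c=p_*$. ∎

## 6. Proof of Proposition C

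We use the standard block estimate for finitely dependent percolation. Consider a translation-invariant nearest-neighbour model in which each edge is determined by independent bits within distance $10L$. If $\mathbb P(\Lambda_L\leftrightarrow\Lambda_{10L}^c)$ is below a constant $\delta_0(d)$, then the radius of the cluster of $0$ has an exponential tail.

Fix $p_0>0$ below the threshold of ordinary bond percolation. Let $T_s$ be the cross formed by the $2d$ axis segments of length $s$ from $0$. It has $2ds$ edges. Both examples use a rapidly increasing sequence of levels $s=s_1,s_2,\dots$.

**(i)** Put $L=\lceil(1-p_0)^{-2ds/(d-1/4)}\rceil$. Whenever $y+T_s$ is fully closed, call $y+(\Lambda_{3L+\sqrt L}\setminus\Lambda_{3L})$ a *wall*. Level $s$ adds every nearest-neighbour edge $e$ with no endpoint in a wall of that level. This is an increasing condition on finitely many edges. It is therefore given by a symmetric family of enhancements $(T,T\cup\{e\})$, each of diameter at least $L$.

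For some $p_1<p_0$, a cross is fully closed with probability $O(L^{-d+1/3})$. At $p_1$, level $s$ fails to add a given edge with probability $O(L^{-1/6})$. So almost surely every edge is added at some level, and $p_c\le p_1$.

At $p_0$, suppose that the levels chosen so far give exponential tails. As the next level $s$ tends to infinity, two events have probability tending to one:

- some $y\in\Lambda_L$ has a fully closed cross;
- no cluster of the earlier levels that meets $\Lambda_{10L}$ has diameter at least $\sqrt L/2$.

On these events, the wall around $y$ separates $\Lambda_L$ from $\Lambda_{10L}^c$. The block estimate lets us continue the induction. Hence no truncation percolates at $p_0$, and $\lim_Lp_L\ge p_0>p_c$.

**(ii)** Put $L=\lceil p_0^{-2s}/s\rceil$. Level $s$ adds all nearest-neighbour edges of $\Lambda_L(y)$ whenever $y+T_s$ is open. At $p_0$, a box of this level meets $\Lambda_{11L}$ with probability $O(s^{-d})$.

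Write $L_j$ for the value of $L$ at level $s_j$. By the block estimate and induction, we can choose $s_j\ge2^j$ so that two properties hold at $p_0$. Every finite set of levels gives exponential tails, and the levels before the $j$th connect $\Lambda_{L_j}$ to $\Lambda_{10L_j}^c$ with probability at most $1/j$. Then
$$\mathbb P_{p_0}(|\mathcal C|=\infty)\le1/j+\sum_{i\ge j}O(s_i^{-d})\longrightarrow0.$$

On the other hand, $\Lambda_L$ contains at least $c(L/s)^d$ disjoint crosses. So at every level and every $p$,
$$\mathbb P_p(|\mathcal C|\ge L^d)\ge c\min\big(1,\ s^{-2d}(p/p_0)^{2ds}\big).$$
For $p>p_0$ this gives percolation, so $p_c=p_0$. For $p<p_0$ it is the stated bound with $n=L^d$. ∎
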